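\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{asser}[thm]{\sc Assertion}

\newcommand{\rth}{{\mathbb{R}^3}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Si}{{\Sigma}}
\newcommand{\ac}{{\mathcal A}}
\newcommand{\ec}{{\mathcal E}}
\newcommand{\hc}{{\mathcal H}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\title{The Topological Classification of Minimal Surfaces\\ in $\rth$ with Nonnegative Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify up to ambient isotopy the surfaces in $\rth$ that are properly embedded and minimal for some complete metric of nonnegative Ricci curvature. The genus and the number of ends may be infinite, and nothing is assumed about the metric at infinity.
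\end{abstract}

\section{Introduction.}

In 1970, Lawson \cite{La} showed that a closed embedded minimal surface in a three-sphere of positive Ricci curvature is unknotted. In Euclidean space the corresponding problem was solved in stages. Meeks and Yau \cite{MY2} treated surfaces of finite topology, Frohman \cite{Fr} triply periodic surfaces, and Frohman and Meeks \cite{FM1} surfaces with one end. Frohman and Meeks \cite{FM3} then proved that a properly embedded minimal surface in Euclidean space is determined up to isotopy by its topological type, the ordering of its ends and the parity of its middle ends. More recently Chu and Franz \cite{CF} proved an unknotting theorem for free boundary minimal surfaces in compact strictly convex three-manifolds of nonnegative Ricci curvature. We know of no classification of minimal surfaces of infinite topology in a curved $\rth$.

We show here that the Frohman--Meeks theorem needs only Lawson's curvature hypothesis, in its weak form. The ends of the surface still carry a linear ordering, defined up to reversal, and each middle interval of ends has a parity (see Section 2).

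\begin{thm}[Topological Classification Theorem]\label{main}
Let $g$ and $g'$ be complete metrics of nonnegative Ricci curvature on $\rth$. Let $F$ and $F'$ be connected properly embedded surfaces, minimal for $g$ and $g'$ respectively. Then $F$ and $F'$ are ambiently isotopic if and only if some homeomorphism $F\to F'$ preserves or reverses the ordering of the ends and preserves the parity of every middle interval.
\end{thm}

When both metrics are flat this is the theorem of \cite{FM3}. The hypothesis covers every complete noncompact three-manifold of positive Ricci curvature \cite{SY}, and every one of nonnegative Ricci curvature whose universal cover does not split \cite{Li}, since these are diffeomorphic to $\rth$. We do not know whether nonnegative scalar curvature would suffice, and we do not determine which values of the invariants occur.

The Euclidean proof rests on three results, each of which has to be replaced. First, the ordering of the ends \cite{FM2} comes from the fact that stable ends are asymptotic to parallel planes and catenoids. We prove instead that any finite family of disjoint minimal annuli is topologically parallel at infinity. Second, Freedman \cite{Fd} decomposed the complements of a Euclidean minimal surface along disks. We prove his theorem for all our metrics, using a splitting theorem of Cucinotta and Mondino \cite{CM}. Third, middle limit ends are excluded by Collin, Kusner, Meeks and Rosenberg \cite{CKMR}. We have no analogue of this result. Our topological argument therefore allows an arbitrary ordered space of ends, and it cannot use a proper family of separating planes.

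The proof is arranged as follows. Section 3 treats finite families of minimal annuli. In Section 4 we construct a proper family $\ac$ of annuli disjoint from $F$, whose exterior is a solid of revolution in which $F$ is a Heegaard surface. In Section 5 we classify such Heegaard surfaces.

\section{Preliminaries.}

From now on $g$ is a complete metric on $\rth$ with $\Ric\ge0$, and $F$ is a connected properly embedded minimal surface. By Lemma \ref{onto} below and Alexander's theorem, a compact $F$ is an unknotted sphere, so we take $F$ noncompact. The closures $H_0,H_1$ of the two components of $\rth-F$ are the \emph{sides} of $F$. They are irreducible. We write $\ec(F)$ for the space of ends of $F$.

An \emph{annular end} is a properly embedded copy of $S^1\times[0,\infty)$. Finitely many disjoint annular ends can be changed in a compact set so as to become disjoint proper planes: surger a large sphere until it meets them in essential circles only, and cap off the last circle on each. In particular an annular end $A$ disjoint from $F$ divides $\ec(F)$ into two closed sets. If both sets are nonempty and $A$ is $\pi_1$-injective in the side containing it, we call this partition a \emph{gap} of $F$, and say that it \emph{lies on} that side.

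\begin{thm}[Ordering Theorem]\label{order}
There is a linear ordering of $\ec(F)$, unique up to reversal, whose partitions into two nonempty closed intervals are exactly the gaps of $F$. Each gap lies on only one side of $F$.
\end{thm}

This is proved in Section 4. A \emph{middle interval} is the set of ends between two gaps. It is \emph{even} if the two gaps lie on the same side and \emph{odd} otherwise. These notions are plainly invariant under homeomorphisms of $\rth$, which gives the ``only if'' part of Theorem \ref{main}. In Euclidean space the gaps are given by the planar and catenoidal ends constructed in \cite{FM3}, and every middle end is isolated. So we recover the ordering and the parity used there.

We shall need two splitting theorems.

\begin{thm}\label{split}
Let $M$ be a complete connected three-manifold with $\Ric\geq0$ and nonempty mean convex boundary.
\begin{enumerate}
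\item {\rm (Kasue \cite{Ka})} If $M$ is noncompact and $\partial M$ is compact, then $M$ is isometric to $\partial M\times[0,\infty)$.
\item {\rm (Cucinotta--Mondino \cite[Corollary 1.7]{CM})} If $\partial M$ is disconnected, then $M$ is isometric to a product $\Si\times[0,l]$.
\end{enumerate}
\end{thm}

\begin{lem}\label{onto}
A closed embedded minimal surface in $(\rth,g)$ is a sphere. If $H$ is a side of the noncompact surface $F$, then every arc in $H$ with endpoints on $F$ is homotopic into $F$ relative to its endpoints, and $H$ contains no closed incompressible surface of positive genus.
\end{lem}

\begin{proof}
The exterior of a closed minimal surface is a product, and $\rth$ is simply connected at infinity. This proves the first statement.

If $\pi_1(F)\to\pi_1(H)$ is not onto, the cover of $H$ associated with its image has disconnected boundary, so it is $F\times[0,l]$. Then $H$ is a twisted $I$-bundle over a properly embedded one-sided surface, and $\rth$ contains no such surface. Finally, a closed incompressible surface would bound a compact region $U\subset H$ disjoint from $F$. By van Kampen's theorem and the surjectivity just proved, $\pi_1(\partial U)\to\pi_1(U)$ would be an isomorphism, which is impossible in positive genus.
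\end{proof}

All stable minimal surfaces below are two-sided. They satisfy interior curvature estimates \cite{Sc}. A complete one without boundary is totally geodesic and has $\Ric(\nu,\nu)=0$, hence nonnegative Gauss curvature \cite{SY}. By Fischer-Colbrie \cite{FC}, a complete one with compact boundary has finite topology. Moreover each of its ends is conformally $S^1\times[0,\infty)$ and carries a positive Jacobi function $u$ for which $u^2g$ is complete.

\begin{lem}\label{area}
Each such end has infinite area.
\end{lem}

\begin{proof}
Write the metric as $\lambda^2(dt^2+d\theta^2)$. The Jacobi and Gauss equations give $\Delta_0\log(u\lambda)\le-|\nabla_0\log u|^2$ in the flat coordinates. Let $m(t)$ and $a(t)$ be the averages over $\theta$ of $\log(u\lambda)$ and $\log u$. Then $m''\le-(a')^2$, and $m'\ge0$ by the Cohn-Vossen inequality for $u^2g$. Hence $m'(t)\ge\int_t^\infty(a')^2$, and
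\[
m(t)-m(0)\ge\int_1^t s\,(a')^2\,ds\ge a(t)-a(1)-\tfrac14\log t .
\]
By Jensen's inequality the area is at least $2\pi\int e^{2(m-a)}dt=\infty$.
\end{proof}

We use the following standard facts about least area surfaces \cite{MY1,FHS,HS}. Let $X\subset\rth$ be a compact irreducible domain with piecewise smooth mean convex boundary. An incompressible surface $S$ with $\partial S\subset\partial X$ is isotopic rel $\partial S$ to a surface of least area, some of whose components may lie in $\partial X$. This surface also has least area in its homotopy class. Two such surfaces with disjoint boundaries do not cross if they can be isotoped apart. For a sequence of such surfaces, if some boundary curves converge smoothly, then their intrinsic neighborhoods of any fixed radius subconverge smoothly.

The same facts hold when $X$ is noncompact and its metric equals $g$ outside a compact set, provided that each component of $S$ either has boundary or cannot be homotoped off some compact set. To see this, minimize in an exhaustion of $X$, changing the metric near each frontier to make it mean convex. The minimizers have bounded area. If they did not stay in a compact set, they would subconverge to a surface with a stable end of finite area, contrary to Lemma \ref{area}.

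\begin{lem}\label{far}
Suppose that $F$ has infinite topology, and let $K$ be a compact subset of a side $H$. There is an $r$ such that, for every compact embedded stable minimal surface $\Si\subset H$, each point of $\Si\cap K$ is within intrinsic distance $r$ of $\partial\Si$.
\end{lem}

\begin{proof}
Otherwise the curvature estimates produce a lamination of a closed subset of $H$ by complete totally geodesic surfaces of nonnegative Gauss curvature. The surface $F$ does not have nonnegative curvature, since its topology is infinite. So the lamination misses $F$, by the maximum principle. The completion of the complementary region containing $F$ has disconnected minimal boundary. By Theorem \ref{split} it is a product, so $F$ has nonnegative curvature after all.
\end{proof}

\section{Finite families of minimal annuli.}

\begin{prop}\label{parallel}
Let $A_1,\dots,A_k$ be disjoint minimal annular ends in $(\rth,g)$. Outside some ball, the pair $(\rth,\bigcup A_i)$ is diffeomorphic to $(S^2,\,k\text{ parallel circles})\times[0,\infty)$.
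\end{prop}

Complete the $A_i$ to disjoint planes, and let $X$ be the closure of a component of their complement. Then $X$ is simply connected and has one end, and $\partial X$ is minimal outside a compact set.

The first lemma uses the level set method of Stern \cite{St}. The computation for $3$-harmonic functions without critical points appears in \cite{MaY}. Level sets have been used to find exhaustions of small genus in \cite{CLX,YZ}.

\begin{lem}\label{chi}
Every compact $K\subset X$ is separated from infinity by a compact connected surface $Q$ with $\partial Q\subset\partial X$ and $\chi(Q)\ge0$.
\end{lem}

\begin{proof}
Enlarge $K$ to a connected domain with connected complement that contains the nonminimal part of $\partial X$. Let $\eta>0$. Balls have at most cubic volume growth, so there is a logarithmic cutoff function $f$, equal to $0$ near $K$ and to $1$ near infinity, with $\int|\nabla f|^3<\eta$. Choose a connected compact domain $K'$ with connected complement, outside which $f=1$. We take the frontiers of $K$ and $K'$ orthogonal to $\partial X$.

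Let $Z$ be the double of $\overline{K'-K}$ along $\partial X$. Near $\partial X$ its metric is $dt^2+g_{|t|}$. Replace $|t|$ by a smooth even function $\phi$, equal to $|t|$ for $|t|\geq\delta$, with $0\le\phi''\le C/\delta$. In the scalar curvature $\phi''$ is multiplied by the mean curvature of a parallel surface, which is $O(\delta)$. So the scalar curvature stays bounded as $\delta\to0$, and for small $\delta$ its negative part satisfies $\|\Scal_-\|_{3/2}<\eta$.

Let $u\colon Z\to[0,1]$ minimize $\int(|\nabla u|^2+\epsilon^2)^{3/2}$ with the boundary values of $f$. For small $\delta$ and $\epsilon$ we have $\int|\nabla u|^3<3\eta$. The function $u$ is smooth and invariant under reflection. With $\nu=\nabla u/|\nabla u|$, it satisfies
\[
\Delta u=-\theta\,u_{\nu\nu},\qquad \theta=\frac{|\nabla u|^2}{|\nabla u|^2+\epsilon^2}.
\]
Let $Q_t$ be the part of a regular level $\{u=t\}$ in $X$. By the maximum principle both sides of $Q_t$ in $X$ are connected. As $X$ is simply connected, $Q_t$ is connected.

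Put $s=(|\nabla u|^2+\tau^2)^{1/2}$, $\sigma=|\nabla u|^2/s^2$ and $V_\tau=\nabla s-s^{-1}\Delta u\,\nabla u$. Bochner's formula gives
\[
s\dv V_\tau=|\nabla^2u|^2-\sigma|\nabla^2u(\nu,\cdot)|^2-(\Delta u)^2+\sigma u_{\nu\nu}\Delta u+\Ric(\nabla u,\nabla u).
\]
The trace of $\nabla^2u$ on $\nu^\perp$ is $-(1+\theta)u_{\nu\nu}$, so the first four terms add up to at least $\frac12(1-\theta^2)u_{\nu\nu}^2\ge0$. At critical points $\Delta u=0$. Thus $\dv V_\tau\ge-C|\nabla u|$ everywhere, uniformly in $\tau$.

At regular points, let $II$, $\hc$ and $\kappa$ be the second fundamental form, mean curvature and Gauss curvature of the level set. There $V_\tau\to V$ as $\tau\to0$, where $V\cdot\nabla u=-\hc|\nabla u|^2$. Using the Gauss equation and $u_{\nu\nu}=-\hc|\nabla u|/(1+\theta)$, we find
\[
\dv V\ge|\nabla u|\big(|II|^2+\Ric(\nu,\nu)-\hc^2\big)-\hc u_{\nu\nu}
\ge|\nabla u|\big(\tfrac12\Scal-\kappa+\tfrac14\hc^2\big).
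\]
Fix a nonzero $\psi\in C_c^\infty(0,1)$. Integration by parts and Fatou's lemma give
\[
\int_{\nabla u\neq0}\psi(u)^2\dv V\le\int_{\nabla u\ne0}2\psi\psi'\hc|\nabla u|^2 .
\]
Apply the coarea formula. On each regular level use the Gauss--Bonnet theorem and $2\psi\psi'\hc|\nabla u|\le\frac14\psi^2\hc^2+4(\psi')^2|\nabla u|^2$. The result is
\[
-4\pi\int_0^1\psi(t)^2\chi(Q_t)\,dt\le4\int_Z(\psi')^2|\nabla u|^3+\frac12\int_Z\psi^2\Scal_-|\nabla u| .
\]
The right side tends to $0$ with $\eta$. So $\chi(Q_t)\le-1$ cannot hold for all regular $t$.
\end{proof}

When $K$ is large, $Q$ meets each plane of $\partial X$ in an odd number of circles enclosing $K$. Since $Q$ is a disk or an annulus, $\partial X$ has at most two components. So the planes are linearly ordered.

Suppose $\partial X$ is one plane. After capping off a trivial boundary circle if necessary, $Q$ is a disk. Successive disks cut $X$ into balls, and $X$ is a half-space.

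Suppose $\partial X$ is two planes. Then there are disjoint annuli $Q_1,Q_2,\dots$ tending to infinity, each joining the two planes. Let $Y_n$ be the region between $Q_n$ and $Q_{n+1}$. It is bounded by a torus, on which a component $\mu$ of $\partial Q_n$ bounds a disk outside $Y_n$. So $Y_n$ is a knot exterior with meridian $\mu$, and it is a product $Q_n\times I$ when the knot is trivial. Proposition \ref{parallel} therefore follows from the next lemma, by matching the product structures along the $A_i$.

\begin{lem}\label{knots}
Only finitely many of these knots are nontrivial.
\end{lem}

\begin{proof}
Suppose not, and consider only those $n$ for which the knot is nontrivial. Let $Y$ be the part of $X$ beyond $Q_1$. It is bounded by $Q_1$ and by two annular ends $A_\pm$, which we may take to be minimal. The group $\pi_1(Y)$ is the amalgam of the knot groups over $\langle\mu\rangle$. Since the edge groups are cyclic,
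\begin{equation}\label{amal}
\pi_1(\partial Y_n)\text{ is not conjugate into the group of a component of }Y-Y_n .
\end{equation}
Change the metric in a compact connected neighborhood $K$ of $Q_1$ in $Y$ so that $\partial Y$ is mean convex. Then $\partial Y_n$ is isotopic to a least area torus $T_n$, which meets $Y_n$ by (\ref{amal}). These tori bound disjoint knot exteriors $U_n$. Each $T_n$ meets $K$, since by Lemma \ref{onto} it cannot be minimal for $g$. By the Bishop--Gromov theorem there are two cases.

\medskip\noindent\emph{Case 1: balls of radius $r$ have volume at least $cr^3$.} Here Busemann functions confine the tori (compare Shen \cite{Sh}). Fix a point $p$. The points of $B_{2r}(p)$ that lie on no ray from $p$ have volume $o(r^3)$. So if $r=d(p,x)$ is large, $x$ is within $r/10$ of some ray from $p$. The Busemann function $b$ of that ray satisfies $b(x)\ge4r/5$, while $b\le d(p,\cdot)$.

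We claim that $b$ attains its maximum on $T_n$ at a point of $K$. Suppose the maximum $m$ is attained at $y\notin K$, and let $d$ be the distance to a small disk of $T_n$ about $y$. Near $y$, on the side of the asymptotic ray from $y$, the function $d-b+m$ is nonnegative and superharmonic, and it vanishes on that ray. So it vanishes identically, and $b=m$ on $T_n$ near $y$. As $T_n$ is connected and meets $K$, the claim follows. Hence all the $T_n$ lie in one compact set, which is absurd.

\medskip\noindent\emph{Case 2: $\vol B_r(p)=o(r^3)$.} We first use Gromov's $\mu$-bubbles \cite{Gr} to control the way a minimal surface can reach $K$.

\begin{asser}\label{tongue}
There is a compact $K'\supset K$ with the following property. Let $S\subset\operatorname{int}Y$ be a compact connected two-sided embedded surface that meets $K$, is minimal outside $K$, and has nonempty boundary disjoint from $K'$. Then $S$ contains a simple closed curve homologous in $Y$ to $\pm\mu$.
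\end{asser}

To prove this, take $L$ large and let $K'\supset Y\cap B_{5L}(p)$ have connected complement in $Y$. Let $\Omega$ be $Y$ cut open along $S$. Let $\rho$ be a smooth approximation to $d(p,\cdot)$ on $\Omega$, with $|\nabla\rho|\le2$ and with gradient tangent to $\partial\Omega$ on the band $L\le\rho\le(1+\pi)L$. We may assume that the ends of the band are regular levels. On the band put
\[
h=\frac{8}{3L}\cot\frac{\rho-L}{L},\qquad\text{so that}\qquad|\nabla h|-\frac34h^2\le\frac{16}{3L^2}.
\]
By the coarea formula there is a $t\in(2L,3L)$ such that the frontier of $E_0=\{\rho<t\}$ has area $o(L^2)$. Minimize
\[
\operatorname{Area}(\text{frontier of }E)-\int(1_E-1_{E_0})\,h
\]
among sets that agree with $E_0$ outside a compact subset of the open band. A minimizer exists, and its frontier $\Si$ is smooth and orthogonal to $\partial\Omega$ \cite{CL}. Comparison with $E_0$ gives $\operatorname{Area}(\Si)\le o(L^2)+C\vol B_{5L}(p)/L=o(L^2)$, uniformly in $S$. Since $\partial\Omega$ is minimal in the band, the second variation of each component $\Si'$ with unit speed gives
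\[
0\le2\pi\chi(\Si')+\int_{\Si'}\big(|\nabla h|-\tfrac34h^2\big)\le2\pi\chi(\Si')+o(1).
\]
So for large $L$ every component with boundary is a disk or an annulus.

Now $\Si$ meets $A_+$ in an odd number of essential circles, and none of these bounds a disk in $Y$. Hence some annulus of $\Si$ runs from such a circle to $A_-$ or to $S$. An annulus running to $A_-$ would be disjoint from $S$ and would separate $K$ from $\partial S$, which is impossible. So the annulus runs to $S$, and the assertion is proved.

\medskip
Let $K''$ be a compact neighborhood of $K'$. The $U_n$ are disjoint, so $\vol(U_n\cap K'')\to0$, while the $T_n$ have uniformly bounded curvature in $K''$. Hence for large $n$ the domain $U_n$ consists, near $K'$, of layers between almost parallel sheets of $T_n$. The thickness of these layers tends to $0$ as $n\to\infty$. Thus $U_n\cap K'$ lies in a compact $I$-bundle $J\subset U_n\cap K''$, whose horizontal boundary is in $T_n$ and whose vertical boundary misses $K'$.

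The layers have uniformly bounded geometry. So we may choose the vertical boundary of $J$ to lie on tubes of a small fixed radius about curves of bounded geometry in the layers, with $U_n-J$ on the inside of each tube. Let $J_0$ be the union of the components of $J$ that meet $K$. Then the closure of $U_n-J_0$ misses $K$ and is mean convex for $g$.

Let $J'$ be a component of $J_0$, and let $S$ be a component of its horizontal boundary that meets $K$. For large $n$, (\ref{amal}) shows that $S$ is planar. By Assertion \ref{tongue} it contains a generator of $H_1(U_n)\cong H_1(Y)$. So $S$ is an annulus about this generator with some disks removed.

The bundle $J'$ is trivial. Indeed, the boundary of a M\"obius band in it would either be trivial on $T_n$, giving a projective plane in $\rth$, or be a generator of $H_1(U_n)$ divisible by two. The vertical annuli over the boundaries of the removed disks cut off balls from $U_n$, because $T_n$ is incompressible. Apart from these balls, then, $U_n-J_0$ is obtained by cutting $U_n$ along annuli whose cores generate $H_1(U_n)$.

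Such an annulus divides $U_n$ into two pieces bounded by tori. By the Mayer--Vietoris sequence its core generates the homology of each piece, so they are not both solid tori. Repeating this, we see that some component of $U_n-J_0$ is a nontrivial knot exterior. It is mean convex for $g$, so it contains a least area torus. This contradicts Lemma \ref{onto}.
\end{proof}

\section{Construction of the family of annuli $\ac$.}

For the flat metric, the decomposition in the next theorem is due to Freedman \cite{Fd}.

\begin{thm}\label{freed}
Each side $H$ of $F$ contains a locally finite family of disjoint disks, with boundaries on $F$, which cuts it into balls and copies of $S^1\times\R\times[0,\infty)$. In each piece $W$ of the second kind, $S^1\times\{0\}\times[1,\infty)$ is isotopic to an annular end $A_W$ that is either minimal or a parallel copy of an annular end of $F$.
\end{thm}

\begin{proof}
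By a \emph{wall} we mean a $\pi_1$-injective annular end in $H$ that meets $F$ exactly in its boundary and is minimal outside a compact set.

\begin{asser}\label{walls}
There is a locally finite family of disjoint disks and walls which cuts $H$ into pieces whose boundaries have finite topology.
\end{asser}

If $F$ has finite topology the empty family will do, so assume that it does not.

Given a compact subsurface $G\subset F$, thicken it into $H$, attach $2$-handles along compressing disks as long as possible, and fill in spheres. We obtain a compression body $C(G)$ whose frontier $\Si(G)$ is incompressible. By Lemma \ref{onto}, $\Si(G)$ has no closed components, and we take it to have least area. If $G\subset\operatorname{int}G'$, the handles of $C(G)$ can be isotoped off the incompressible surface $\Si(G')$. So the least area surfaces do not cross, and $C(G)\subset C(G')$.

Let $K\subset H$ be compact and connected and meet $F$. By Lemma \ref{far} there is a compact connected $\Lambda\subset F$ such that $C(G)$ misses $K$ whenever $G\subset F-\Lambda$. Let $O$ be the union of the components of $F-\Lambda$ of infinite topology. Exhaust $O$ by compact subsurfaces $G_m$, whose inner boundaries converge smoothly to $\partial O$ and whose outer boundaries diverge.

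By Lemma \ref{far}, the part of $\Si(G_m)$ in any compact set stays a bounded intrinsic distance from the inner boundary. Hence a subsequence converges smoothly to a proper stable surface $\Si$ with boundary $\partial O$, every component of which has boundary. By \cite{FC}, $\Si$ has finite topology. No component of $\Si$ lies in $F$, since it misses $K$ and so would be a component of $\overline O$. The boundary is covered once, so the maximum principle shows that $\Si$ is embedded, has multiplicity one, and meets $F$ only in $\partial O$. It is the frontier of the closure $C$ of $\bigcup C(G_m)$.

The ends of $\Si$ are $\pi_1$-injective in $H$. Otherwise the core of one of them is a limit of curves that bound disks in $\Si(G_m)$. These are least area disks, so their areas are bounded, and in the limit they cover the end. This contradicts Lemma \ref{area}.

Write $\Si$ as the union of a compact core $\Si_c$ and annular ends. For large $m$, the surface $\Si(G_m)$ contains a nearby copy of $\Si_c$, and $C(G_m)$ is $\Si(G_m)\times I$ with $1$-handles attached. We get a product $P=\Si_c\times[0,1]\subset C$ with $\Si_c\times\{0\}=\Si_c$, whose top lies in $F$ except for finitely many disks, the feet of $1$-handles. Each end of $\Si$, extended vertically through $P$ to $F$, is a wall. These walls and disks lie in $C$ and cut off the region $\Omega=\overline{H-C}\cup P$. This region contains $K$, and $\Omega\cap F$ has finite topology.

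Repeat the construction for an exhaustion $K_1\subset K_2\subset\cdots$ of $H$, where $K_{j+1}$ contains $P_j\cup\Lambda_j$. Then $C_{j+1}\subset C_j$, and $C_{j+1}$ misses $\Si_j$ by the maximum principle. So the walls and disks of stage $j+1$ miss $\Omega_j$. Those of stage $j$ miss $K_j$. Together they form the family required by the assertion.

\medskip
Let $U$ be one of the pieces. The ends of $\partial U$ are minimal annuli. By Proposition \ref{parallel}, $U$ is a compact manifold with some disjoint disks and annuli removed from its boundary. Cut $U$ along finitely many further disks, with boundaries in $F$, until every piece $U'$ has incompressible boundary.

Every arc in $U'$ with endpoints on $\partial U'$ is homotopic into $\partial U'$. To see this, move its endpoints to $F$ and take the homotopy given by Lemma \ref{onto}. Make it transverse to the cutting surfaces, and remove circles of intersection by $\pi_1$-injectivity. The part adjacent to the given arc is the required homotopy.

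So $\partial U'$ is connected and $\pi_1(\partial U')\to\pi_1(U')$ is an isomorphism. By the product theorem \cite[Theorem 10.2]{He}, $U'$ is a ball or is $\partial U'\times[0,\infty)$. In the second case its end has cross-section a disk or an annulus, so $U'$ is a half-space or is $S^1\times\R\times[0,\infty)$. A half-space is adjacent to no wall, and we cut it into balls by further disks.

Each of the two boundary ends of a remaining piece is a wall or an end of $F$. Reglue these pieces along the walls. They form chains, and no chain closes up, because a closed chain would have compact frontier and would contain a neighborhood of infinity in $\rth$. The union $W$ of a chain is again $S^1\times\R\times[0,\infty)$. For $A_W$ take the minimal end of one of its walls or, if there is none, a parallel copy of an end of $\partial W$.
\end{proof}

Let $\ac$ be the family of all the $A_W$, for both sides of $F$. It is locally finite. We are free to shorten its members by removing compact collars.

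\begin{prop}\label{rot}
After its members are shortened, $\ac$ is carried by a diffeomorphism of $\rth$ to a family obtained by rotating disjoint proper rays in a half-plane about its edge.
\end{prop}

\begin{proof}
Enumerate $\ac$ as $A_1,A_2,\dots$. Every finite subfamily satisfies the conclusion of Proposition \ref{parallel}, since that conclusion is unaffected by adding parallel copies.

Suppose that $B_n$ is a ball outside which $A_1,\dots,A_n$ are parallel, and which misses the later annuli. Choose a much larger ball $B_{n+1}$ outside which $A_1,\dots,A_{n+1}$ are parallel. Shorten $A_{n+1}$ until it meets $B_{n+1}$ in a short collar, and shorten the later annuli until they miss $B_{n+1}$.

The annuli $A_1,\dots,A_n$ cut $\partial B_{n+1}$ into disks and annuli that are incompressible in the product regions outside $B_n$. These pieces are therefore isotopic to levels. So the shell between $B_n$ and $B_{n+1}$ is a product compatible with $A_1,\dots,A_n$, and $A_{n+1}$ meets $\partial B_{n+1}$ in one more parallel circle. Each annulus is shortened only finitely often, and we may choose the $B_n$ to exhaust $\rth$. The proposition follows.
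\end{proof}

Let $N$ be the complement of an open regular neighborhood of $\bigcup\ac$. Give a component of $\partial N$ the \emph{color} $c$ if it lies in $H_c$. By Theorem \ref{freed}, $H_c\cap N$ is obtained from a collar on the boundary of color $c$ by adding a locally finite family of $0$-handles and $1$-handles. Dually, $N$ is obtained from $F\times I$ by adding a locally finite family of $2$-handles and $3$-handles. Hence the inclusion of $F$ in $N$ identifies their spaces of ends.

\begin{proof}[Proof of Theorem \ref{order}]
In the picture of Proposition \ref{rot} the ends of $N$ are linearly ordered. Any two are separated by a member of $\ac$, and there is an end between any two members and beyond each member. So $\ac$ corresponds bijectively to the partitions of $\ec(F)$ into two nonempty closed intervals, and all these partitions are gaps.

Conversely, let $A\subset H$ be an annular end that defines a gap. Outside a compact set it meets the disks of Theorem \ref{freed} in circles that are trivial in $A$. Surger $A$ along these circles, discard the resulting spheres, and shorten it. This does not change the partition, and it places $A$ in one piece $W$. The closure of $\rth-W$ has two ends, one at each end of $\partial W$, and they are separated by $A_W$. So $A$ defines the same gap as $A_W$, on the same side.

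Finally, an end $y$ lies between $x$ and $z$ exactly when no gap separates $y$ from both. This gives uniqueness.
\end{proof}

\section{The structure of a Heegaard surface in a solid of revolution.}

This section is purely topological. A \emph{solid of revolution} $M$ is obtained by rotating a closed simply connected subsurface $\Pi$ of a half-plane, where $\Pi$ meets the axis in a connected or empty set. We require $\partial M$ to be nonempty and to be divided by finitely many circles of revolution into parts $R_0$ and $R_1$, of colors $0$ and $1$. A compact $M$ is a ball or a solid torus. We call it \emph{exceptional} if it is a solid torus whose boundary has only one color.

A \emph{splitting} of $M$ is a connected surface, bounded by the dividing circles, which separates $M$ into $V_0$ and $V_1$. Here $V_c$ is obtained from $R_c\times I$ by adding a locally finite family of $0$-handles and $1$-handles. Equivalently, a splitting is the middle level of a locally finite handle decomposition running from $R_0$ to $R_1$. If $\ac$ is nonempty, $F$ is a splitting of $N$.

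We use amalgamation of splittings \cite{Su} and two classical theorems. By Waldhausen \cite{Wa}, splittings of $S^3$ are standard, so a reducible splitting of an irreducible manifold is stabilized. By Casson and Gordon \cite[Lemma 1.1]{CG}, Haken's lemma holds for splittings with boundary. In particular, given a disk with boundary in $R_c$ in a compact irreducible manifold, a splitting can be isotoped to meet the disk in one circle and to induce a splitting of the manifold cut along it.

A \emph{cross-section} $Q$ is a compact properly embedded disk or annulus of revolution. It separates $M$ into $M'$ and $M''$. If $\partial Q$ has only the color $c$, give $Q$ that color. Otherwise divide $Q$ into two colors by a circle.

Splittings of $M'$ and $M''$ have a \emph{sum}. If $Q$ has two colors, the sum is their union. If $Q$ has the color $c$, the sum is obtained by joining them with a tube that crosses $Q$ once and is vertical in the collars of $R_c$. The sum is a splitting of $M$, well defined up to isotopy. Its genus is the sum of the two genera, and a stabilization can be slid from either summand to the other.

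The proof of the next lemma combines Frohman's reducing argument \cite{Fr} with outermost arc arguments of the kind used by Scharlemann and Thompson \cite{ST}.

\begin{lem}\label{compact}
If $M$ is compact, each splitting of $M$ is isotopic to a stabilization of one fixed splitting. The latter has genus one if $M$ is exceptional and genus zero otherwise.
\end{lem}

\begin{proof}
For a ball with at most one dividing circle this is Waldhausen's theorem. If a ball has more circles, cut it along a disk cross-section with boundary between two of them. By Casson--Gordon every splitting is a sum along this disk, and we use induction. An exceptional $M$ is reduced to a ball in the same way, by a meridian disk.

It remains to treat $M=S^1\times\Pi$, where $\Pi$ is a polygon with $2k$ sides of alternating colors. Choose $k-1$ disjoint arcs in $\Pi$ that connect the sides of color $0$. The frontier of a neighborhood of $R_0$ and these arcs is a planar splitting. Any two such trees of arcs are related by slides, so this splitting is well defined. We show by induction on $k$ that every unstabilized splitting $F$ is this one. If $F$ is incompressible in $V_1$, then $V_1=R_1\times I$, so $k=1$ and we are done.

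Otherwise regard $\Pi$ as a meridian disk. Isotope it rel boundary so that $\Pi\cap V_0$ consists of interior disks and of $k$ \emph{side disks}, each meeting $R_0$ in a side and $F$ in an arc. Choose $\Pi$ and a compressing disk $E\subset V_1$ to minimize first the number of these disks and then the number of components of $E\cap\Pi$.

Cutting $V_0$ along $\Pi$ gives handlebodies. If one of them had positive genus, a core curve of $V_0$ would lie in the ball $M-\Pi$. Haken's lemma, applied to the exterior of this curve, would show that $F$ is reducible. So they are all balls. It follows that $E$ meets $\Pi$, since otherwise $\partial E$ would bound a disk in $V_0$ too. By minimality and an innermost disk exchange, $E\cap\Pi$ contains no circles. Let $\beta$ be an outermost arc of $E\cap\Pi$ in $E$, cutting off a disk $E'$. There are three cases.

\begin{enumerate}
\item \emph{Both ends of $\beta$ lie on the same disk $\Delta$ of $\Pi\cap V_0$.} Then $\beta$ and an arc $a\subset\partial\Delta$ bound a disk $\Pi_0\subset\Pi$ with interior disjoint from $\Delta$. The curve $a\cup(E'\cap F)$ bounds a disk $D$ in one of the balls. If $\Pi_0$ contains other disks of $\Pi\cap V_0$, replacing it by $E'\cup D$ reduces their number. If not, surgery of $E$ along $\Pi_0$ gives a compressing disk with fewer intersections. Both contradict minimality.

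\item \emph{The arc $\beta$ joins two disks, not both side disks.} Pushing $\Pi$ across $E'$ merges them, which again contradicts minimality.

\item \emph{The arc $\beta$ joins two side disks.} Extend it across them to an arc $\tau\subset\Pi$ joining two sides of color $0$. Pushing $\tau$ across $E'$ makes it an unknotted arc in one of the balls, so it is the core of a $1$-handle of $V_0$. Thus $F$ splits the exterior of $\tau$. In this exterior the annulus $S^1\times\tau$ becomes a disk with boundary of color $0$. By Casson--Gordon, $F$ is a sum along $S^1\times\tau$. Both summands are unstabilized and have smaller $k$, so they are given by trees. Together with $\tau$, these trees give $F$.\qedhere
\end{enumerate}
\end{proof}

The next lemma adapts an idea that Taylor \cite{Ta} used for manifolds with compact boundary.

\begin{lem}\label{engulf}
Let $F$ be a splitting of $M$, let $Z\subset M$ be a compact solid of revolution cut off by cross-sections, and let $c\in\{0,1\}$. There is a compact solid of revolution $M_1$, containing $Z$ and cut off by cross-sections $S$ disjoint from $Z$, with the following property. After a compactly supported isotopy, $F$ is the amalgamation of a splitting of $M_1$, in which $S$ has color $c$, and splittings of the complementary regions, in which $S$ has color $1-c$.
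\end{lem}

\begin{proof}
By symmetry let $c=1$, and fix a handle decomposition for $F$. Start with the union $M_1$ of finitely many handles and of collars on compact rotationally invariant parts of $R_0$ and $R_1$. By local finiteness we may choose $M_1$ to contain a neighborhood of $Z$ and of the dividing circles, and to contain everything to which its handles and its collar on $R_1$ are attached. Then $F$ is an amalgamation along the frontier $S$, and $\partial S$ consists of circles of revolution.

By amalgamating, we may at any stage discard the components of $M_1$ that miss $Z$ and absorb the compact complementary regions. Then $M_1$ and its complement are irreducible, and $S$ contains no spheres.

Suppose that $S$ is compressible in $M-Z$. Then there is a compressing disk $D$ that misses $Z$ and lies on one side of $S$. Apply Casson--Gordon on that side, using a finite union of handles containing $D$ if the side is noncompact. A neighborhood of $D$ becomes a handle adjacent to $S$, which we transfer to the other side. This compresses $S$ and does not change the amalgamated splitting.

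After finitely many steps $S$ is incompressible in $M-Z$. The components of $M-Z$ are solids of revolution, with trivial or cyclic fundamental group. So $S$ consists of disks and annuli, and it is isotopic rel boundary to a union of cross-sections.
\end{proof}

\begin{lem}\label{cut}
Let a cross-section $Q$ separate $M$ into $M'$ and $M''$, with $M''$ noncompact. If $M'$ is exceptional, assume that $M$ misses the axis and has only one color. Then every splitting $F$ of $M$ is a sum along $Q$, after a compactly supported isotopy.
\end{lem}

\begin{proof}
Let $c$ be a color occurring on $Q$. Choose $Z$ to contain a neighborhood of $Q$, and to contain $M'$ if $M'$ is compact. Lemma \ref{engulf} gives $M_1$ with frontier $S$ of color $1-c$.

Suppose first that $M'$ is not exceptional. Each of the two parts into which $Q$ cuts $M_1$ either equals $M'$ or has both colors, so both have planar splittings. By Lemma \ref{compact}, the splitting of $M_1$ is a stabilization of the sum of these, and so it is a sum along $Q$. Amalgamation changes it only near $S$, away from $Q$. Hence $F$ is a sum too.

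If $M'$ is exceptional, the same argument works provided the splitting of $M_1$ has positive genus. To arrange this, first apply Lemma \ref{engulf} with frontier of color $c$. The resulting solid is exceptional, so its splitting has positive genus. Then apply the lemma in each complementary region, to a neighborhood of the old frontier, with new frontier of color $1-c$. Amalgamate the compact pieces to obtain $M_1$. Amalgamation does not decrease the genus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Only the ``if'' part remains. If $F$ has no gaps, then $\ac$ is empty, and $F$ and $F'$ are Heegaard surfaces of $\rth$ of the same genus. They are isotopic by \cite{FM1} (see also \cite{Ta}).

Otherwise the given homeomorphism induces a bijection between the families $\ac$ and $\ac'$ that preserves or reverses their order. Since parities agree, it preserves colors, after renaming the sides of $F'$ if necessary. A locally finite family of disjoint rays in a half-plane is determined up to diffeomorphism by its order. So by Proposition \ref{rot} the bijection is realized by a diffeomorphism of $\rth$. Composing with the reflection in a plane through the axis if necessary, we may assume that this diffeomorphism preserves orientation, and so is isotopic to the identity. Thus we may assume that $F$ and $F'$ are splittings of the same $N$, with the same genus and the same ends of infinite genus.

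Cut $N$ into compact pieces by a locally finite family of cross-sections, arranged in successive generations. The first piece meets the axis. Every cross-section has a noncompact region $Y$ beyond it, which is the union of one piece $Z$ and finitely many regions $Y_i$ of the next generation. We choose $Z$ to meet the axis if $Y$ does, and to have both colors if $Y$ does.

Apply Lemma \ref{cut} to cut off the $Y_i$ one at a time, starting with $Y=N$ and working outwards. The supports of the isotopies are locally finite. So $F$ becomes the sum of splittings of all the pieces, and so does $F'$.

Now erase every second generation of cross-sections. Each exceptional piece is then the union of at least two old exceptional pieces, so its splittings have genus at least two. Let $e(Z)$ be the number of stabilizations in the summand of $F$ in the piece $Z$, as given by Lemma \ref{compact}. Then $e(Z)>0$ exactly when that summand has positive genus. Put $e(Y)=\sum_{Z\subset Y}e(Z)$, and define $e'$ in the same way for $F'$.

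The number $e(Y)$ is infinite exactly when $Y$ contains an end of infinite genus. Hence $e(Y)=\infty$ if and only if $e'(Y)=\infty$. If the genus is finite there are no exceptional pieces, since one would be followed by infinitely many, and then $e(N)$ is the genus. So $e(N)=e'(N)$ in all cases.

Suppose that $e(Y)=e'(Y)$ for a region $Y=Z\cup\bigcup Y_i$. By sliding finitely many stabilizations of $F$ inside $Y$, we can arrange that $e(Z)=e'(Z)$ and that $e(Y_i)=e'(Y_i)$ for every $i$. Indeed, if some $e(Y_i)$ is infinite, that region absorbs any surplus or deficit. If none is, the totals already agree.

Carry out these moves from $N$ outwards. They are locally finite, and in the end $e(Z)=e'(Z)$ for every piece. By Lemma \ref{compact} the summands of $F$ and $F'$ in each piece are isotopic. Hence $F$ and $F'$ are ambiently isotopic.
\end{proof}

\end{document}
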